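\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\D{\mathcal{D}}
\def\F{\mathcal{F}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\al{\alpha}
\def\HS{\mathrm{HS}}

\begin{document}

\title[Finite elements for the stochastic sinh-Gordon equation]{Strong convergence of a finite element method and global well-posedness for the stochastic sinh-Gordon and H{\o}egh-Krohn equations in the full subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the stochastic heat equation on the two-dimensional torus with space-time white noise and a renormalized drift that is a superposition of exponentials $e^{\al u}$. When all charges $\al$ have the same sign, the equation is known to be globally well posed in the whole subcritical range $\al^2<8\pi$. When both signs occur, as in the sinh-Gordon model, the best result known to us requires $\al^2<4\pi$. We close this gap. The solution is constructed as the strong limit of a fully discrete finite element method on unstructured Delaunay meshes, in which the drift is interpolated at the nodes as proposed by Feng, Li and Zhang. The sign structure of the stiffness matrix allows exponential test functions. These give a stability estimate that depends on the noise only through the total mass of its exponentials. We prove existence, pathwise uniqueness and invariance of the Gibbs measure, together with a strong error bound that is algebraic if the charges stay away from zero. For $\al^2>8\pi$ the same method is shown to converge to the linear equation, so the threshold is sharp.
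\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Consider the following initial value problem on the torus $\D=(\R/2\pi\mathbb{Z})^2$:
\begin{alignat}{2}
du&=\Bigl[\Delta u-u-\int \al :\!e^{\al u}\!:\nu(d\al)\Bigr]dt+\sqrt2\,dW &&\qquad\text{in }\D\times(0,T),\label{spde}\\
u(0)&=Z(0)+v_0 &&\qquad\text{in }\D.\label{init}
\end{alignat}
Here $W$ is a two-sided cylindrical Wiener process on $L^2(\D)$ with filtration $\{\F_t\}$, $Z$ is the stationary solution of \eqref{spde} with $\nu=0$, and $v_0\in H^1\cap L^\infty$ is deterministic. The colons denote Wick renormalization. The finite nonnegative measure $\nu$ satisfies
\begin{equation}\label{sub}
\operatorname{supp}\nu\subset[-\al_0,\al_0],\qquad 0<\al_0^2<8\pi .
\end{equation}
We also fix $\al_*\in[0,\al_0]$ with $\nu(\{0<|\al|<\al_*\})=0$. The value $\al_*=0$ is always allowed. A single point mass gives the $\exp(\Phi)_2$, or Liouville, model. Equal masses at $\pm\al$ give the sinh-Gordon model.

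The law $\rho_0$ of $Z(t)$ is the massive Gaussian free field, so $Z(t)$ is not a function. Its Wick exponential $M_\al(t)$ is a random measure, the Gaussian multiplicative chaos, which is nonzero exactly when $\al^2<8\pi$ \cite{Kah,Ber}. Following \cite{DD}, we write $u=Z+v$ and interpret \eqref{spde}--\eqref{init} as
\begin{equation}\label{shift}
\partial_tv-\Delta v+v+\int g_\al(v)M_\al\,\nu(d\al)=0,\quad v(0)=v_0,\qquad g_\al(s)=\al e^{\al s}.
\end{equation}
Equation \eqref{spde} is the Langevin dynamics of the H{\o}egh-Krohn measure \cite{AH}
\begin{equation}\label{gibbs}
\rho_\nu(d\phi)\propto\exp\Bigl(-\int\!\!\int_\D :\!e^{\al\phi}\!:dx\,\nu(d\al)\Bigr)\rho_0(d\phi).
\end{equation}

Weak solutions of such equations can be built from Dirichlet forms \cite{AR}. Fixed point arguments give local strong solutions for small charges \cite{Gar,ORW}. For a single exponential, global well-posedness was proved for $\al^2<4\pi$ in \cite{HKK1,ORW}, and for all $\al^2<8\pi$ by Hoshino, Kawabi and Kusuoka \cite{HKK2}. In that case the drift has a sign, and the maximum principle bounds $e^{\al v}$. This bound is lost when $\nu$ charges both half-lines. For such $\nu$, Kusuoka and Nagoji \cite{KN} obtained global well-posedness when $\al_0^2<4\pi$, the range in which the chaos has second moments. Barashkov and De Vecchi \cite{BD} treated the elliptic stochastic quantization of the sinh-Gordon model in the same range, by a priori estimates and lattice approximation. As far as we know, the range $4\pi\le\al_0^2<8\pi$ has remained open.

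On the numerical side, there is an extensive theory for white noise in one space dimension, from \cite{Gy} to recent work such as \cite{AGK}. Equations that need renormalization have been discretized by spectral methods and on uniform lattices \cite{MZ,HM}. We know of no strong convergence rate for a discretization of \eqref{spde}, even for one exponential.

Our aim is to settle both questions for every $\nu$ satisfying \eqref{sub}. The starting point is an idea of Feng, Li and Zhang \cite{FLZ}, who studied polynomial drifts and a scalar Wiener process. They replace the drift by its nodal interpolant and use a mesh on which the stiffness matrix is diagonally dominant. Then $(\nabla w,\nabla I_h(w^q))\ge0$ for every finite element function $w$ and odd $q$. The same inequality holds with any increasing function in place of the power. We add mass lumping and apply it to a hyperbolic sine, which gives stability, and to a truncation, which gives the error estimate. The resulting bounds are just strong enough to be paired with the chaos for all $\al^2<8\pi$. Testing with monotone functions is classical for equations with $L^1$ or measure data \cite{BS,KR}. Estimating the chaos in Besov spaces with integrability exponent close to one follows \cite{HKK2}.

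The paper proceeds as follows. Section \ref{sec2} contains estimates for the chaos, the definition of a solution, and uniqueness. Section \ref{sec3} introduces the method and proves its stability and convergence. The main result is Theorem \ref{main}, and invariance of \eqref{gibbs} is Corollary \ref{inv}. Section \ref{sec4} shows that the drift disappears in the limit when $\al^2>8\pi$.

\section{Preliminaries and properties of the SPDE solution}\label{sec2}

The constant $C$ may depend on $T$, $\nu$, $\al_0$, $\al_*$, $v_0$, the exponents fixed below and the regularity of the meshes. It never depends on the step sizes or on the regularization parameters $\eps$ and $R$. We write $(\cdot,\cdot)$ for the $L^2(\D)$ inner product, $\langle\mu,\psi\rangle=\int\psi\,d\mu$, and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm on $L^2(\D)$. Set
\[
[s]_R=\max(-R,\min(s,R)),\qquad \Theta(s)=\int_0^s[y]_1\,dy .
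\]
Let $A=I-\Delta$ and $S(r)=e^{-rA}$. The kernel of $S(r)$ satisfies
\begin{equation}\label{diag}
S(r;x,x)=e^{-r}\bigl((4\pi r)^{-1}+O(1)\bigr).
\end{equation}

By \eqref{sub} we can fix $p\in(1,2)$ and $\beta>1$ with $p\beta\al_0^2<8\pi$. Then
\[
\theta=1-\frac1p,\qquad b=\frac{(p-1)\beta\al_0^2}{8\pi},\qquad \kappa=\theta-b
\]
satisfy $0<\kappa<\theta<\frac12$. For a finite signed measure $\mu$ define the Besov norm
\[
\|\mu\|_X=\sum_{k\ge0}r_k^\theta\|S(r_k)\mu\|_{L^p},\qquad r_k=2^{-k}.
\]

We use three standard facts about $H^1$-capacity \cite{EG,FOT}. The averages of $w\in H^1$ over shrinking discs converge outside a set of zero capacity to a quasi-continuous representative, with which we identify $w$. This representative is compatible with sums, products of bounded functions, and composition with Lipschitz functions. Finally, a sequence converging in $H^1$ has a subsequence converging outside a set of zero capacity.

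\begin{lemma}\label{pair}
Let $\mu$ be a difference of two nonnegative measures of finite $X$-norm. Then $\mu$ does not charge sets of zero capacity, and
\begin{equation}\label{pairing}
|\langle\mu,\psi\rangle|\le C\|\mu\|_X\|\psi\|_{L^\infty}^{1-2\theta}\|\psi\|_{H^1}^{2\theta}\qquad\forall\,\psi\in H^1\cap L^\infty .
\end{equation}
\end{lemma}

\begin{proof}
For continuous $\psi\in H^1$, telescoping gives
\[
\langle\mu,\psi\rangle=(S(1)\mu,S(1)\psi)+\sum_{k\ge0}\bigl(S(r_k)\mu,\psi-S(r_k)\psi\bigr).
\]
The conjugate exponent of $p$ is $1/\theta$, and
\begin{equation}\label{interp}
\|y\|_{L^{1/\theta}}\le\|y\|_{L^\infty}^{1-2\theta}\|y\|_{L^2}^{2\theta}.
\end{equation}
Since $\|\psi-S(r)\psi\|_{L^2}\le r^{1/2}\|\psi\|_{H^1}$, we get \eqref{pairing} for continuous $\psi$. A compact set of zero capacity admits smooth functions $0\le\psi_j\le1$ that equal one on it and tend to zero in $H^1$. Applying \eqref{pairing} to each of the two nonnegative measures shows that neither charges this set. The first claim follows by inner regularity. For general $\psi$, apply \eqref{pairing} to $S(r)\psi$ and use dominated convergence along a subsequence $r\to0$.
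\end{proof}

The next lemma treats the continuous and the discrete chaos together. Call a measurable family of operators $K(r)$, $r>0$, with symmetric kernels \emph{admissible} if, for all $x\in\D$,
\begin{gather}
\|K(r)\|_{L^2\to L^2}\le1,\qquad \|K(r;x,\cdot)\|_{L^2}^2\le C/r\qquad(r>0),\label{K1}\\
2\int_r^\infty\|K(s;x,\cdot)\|_{L^2}^2\,ds\le\frac{\beta}{4\pi}\log\frac1r+C\qquad(0<r\le1).\label{K2}
\end{gather}
Given a time $t$ and $|\al|\le\al_0$, put
\[
Y^r(x)=\sqrt2\int_{-\infty}^{t-r}\bigl(K(t-s;x,\cdot),dW(s)\bigr),\qquad
M^r=\exp\Bigl(\al Y^r-\frac{\al^2}{2}\E[(Y^r)^2]\Bigr).
\]

\begin{lemma}\label{chaos}
As $r\to0$, the measures $M^r\,dx$ converge weakly, almost surely, to a nonnegative measure $M$. For $0<r\le1$, $x\in\D$ and $\psi\in C(\D)$,
\begin{gather}
\|M^r(x)\|_{L^p(\Omega)}\le Cr^{-b},\qquad\|M^r(x)\|_{L^2(\Omega)}\le Cr^{-1},\label{mom}\\
\|\langle M-M^r,\psi\rangle\|_{L^p(\Omega)}\le Cr^\kappa\|\psi\|_{L^p},\label{weak}\\
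\bigl(\E\|M-M^r\|_X^p\bigr)^{1/p}\le Cr^{\kappa/2}.\label{Xrate}
\end{gather}
\end{lemma}

\begin{proof}
The left side of \eqref{K2} is the variance of $Y^r(x)$, which gives \eqref{mom}. As $r$ decreases, $M^r(x)$ is a positive martingale. Martingale convergence for a countable dense set of nonnegative $\psi$ yields $M$.

For $r/2\le r'\le r$, It\^o's formula and the stochastic Fubini theorem give
\[
\langle M^{r'}-M^r,\psi\rangle=\sqrt2\,\al\int_{t-r}^{t-r'}\bigl(K(t-s)[\psi M^{t-s}],dW(s)\bigr).
\]
By \eqref{K1} and interpolation, $\|K(r)\|_{L^p\to L^2}\le Cr^{1/2-1/p}$. The Burkholder--Davis--Gundy inequality, followed by Doob's inequality at each $x$, shows that
\[
\E|\langle M^{r'}-M^r,\psi\rangle|^p\le Cr^{\theta p}\int_\D|\psi(x)|^p\,\E\sup_{r/2\le s\le r}M^s(x)^p\,dx\le Cr^{\kappa p}\|\psi\|_{L^p}^p .
\]
Summing over dyadic scales proves \eqref{weak}.

Now take $\psi=S(r_k;x,\cdot)$, for which $\|\psi\|_{L^p}\le Cr_k^{-\theta}$. If $r_k\ge r$, then \eqref{weak} bounds the $k$-th term of $\|M-M^r\|_X$ by $Cr^\kappa$ in $L^p(\Omega)$. If $r_k<r$, write $M-M^r=(M-M^{r_k})+(M^{r_k}-M^r)$. Then \eqref{weak} and \eqref{mom} bound that term by $Cr_k^\theta(r_k^{\kappa-\theta}+r_k^{-b})\le Cr_k^\kappa$. The sum over $k$ is at most $Cr^\kappa(1+|\log r|)$, which implies \eqref{Xrate}.
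\end{proof}

We also need the following bound for centered, jointly Gaussian variables $\xi_0,\xi_1$:
\begin{equation}\label{wick}
\E\bigl|e^{\xi_1-\E\xi_1^2/2}-e^{\xi_0-\E\xi_0^2/2}\bigr|\le\E|\xi_1-\xi_0| .
\end{equation}
To see it, let $\eta=\xi_1-\xi_0$, $\xi_s=\xi_0+s\eta$ and $E_s=e^{\xi_s-\E\xi_s^2/2}$. Then $\partial_sE_s=E_s(\eta-\E[\xi_s\eta])$. Under the measure $E_s\,d\P$, the last factor has the law that $\eta$ has under $\P$. Hence $\E|\partial_sE_s|=\E|\eta|$.

By \eqref{diag}, the family $K=S$ is admissible. We denote the corresponding objects by $Y^r(t)=S(r)Z(t-r)$, $M_\al^r(t)$ and $M_\al(t)$. Taking the limit along $r_k$ gives a version of $M_\al(t)$ that is jointly measurable in $(\al,t,\omega)$. The families $K(r)=S(r+\varrho)$, $\varrho>0$, are uniformly admissible. So \eqref{weak} and \eqref{wick} show that the Wick exponentials of $S(\varrho)Z(t)$ converge to $M_\al(t)$ as $\varrho\to0$. Thus $M_\al(t)$ is the usual chaos of $Z(t)$. Almost surely, $\|M_\al(t)\|_X<\infty$ for $\nu\otimes dt$-almost every $(\al,t)$.

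A process $v$ is called a \emph{solution} of \eqref{shift} if, almost surely,
\[
v\in C([0,T];L^1)\cap L^2(0,T;H^1),\qquad\int_0^T\!\!\int\langle M_\al,|g_\al(v)|\rangle\,\nu(d\al)\,dt<\infty,
\]
and for all $t\in[0,T]$ and $\zeta\in C^\infty(\D)$,
\begin{equation}\label{sol}
(v(t),\zeta)+\int_0^t(v,A\zeta)\,ds+\int_0^t\!\!\int\langle M_\al,g_\al(v)\zeta\rangle\,\nu(d\al)\,ds=(v_0,\zeta).
\end{equation}
By Lemma \ref{pair}, $v(t)$ is defined $M_\al(t)$-almost everywhere, so these integrals make sense.

\begin{lemma}\label{uniq}
Any two solutions of \eqref{shift} coincide almost surely.
\end{lemma}

\begin{proof}
Fix a sample point at which $v$ and $v'$ are solutions. Let $e=v-v'$ and
\[
\mu_t=\int(g_\al(v)-g_\al(v'))M_\al(t)\,\nu(d\al).
\]
The total variation of $\mu_t$ is integrable in time. For almost every $t$, the measure $\mu_t$ charges no set of zero capacity, and $\langle\mu_t,[e]_1\rangle\ge0$ because every $g_\al$ is nondecreasing.

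The function $e_r=S(r)e$ satisfies $\partial_te_r+Ae_r=-S(r)\mu_t$ and $e_r(0)=0$. Since $(Ae_r,[e_r]_1)\ge0$,
\[
\int_\D\Theta(e_r(t))\,dx\le-\int_0^t\langle\mu_s,S(r)[e_r]_1\rangle\,ds .
\]
For almost every $s$, the functions $S(r)[e_r]_1$ are bounded by one and converge to $[e]_1$ in $H^1$ as $r\to0$. They therefore converge in $|\mu_s|$-measure. Dominated convergence gives $\int_\D\Theta(e(t))\,dx\le0$, so $e=0$.
\end{proof}

\section{Fully discrete finite element approximation}\label{sec3}

\subsection{Formulation of the finite element method}

Let $t_n=n\tau$ and $t_N=T$. Take a shape-regular, quasi-uniform family of triangulations of $\D$ with mesh size $h$. Let $V_h$ be the space of continuous piecewise linear functions, with nodes $x_i$, nodal basis $\varphi_i$ and nodal interpolation operator $I_h$. As in \cite{FLZ,XZ}, we assume the Delaunay condition
\begin{equation}\label{mesh}
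a_{ij}:=-(\nabla\varphi_i,\nabla\varphi_j)\ge0\qquad(i\ne j).
\end{equation}
It holds, for example, on uniform meshes of right triangles. No relation between $h$ and $\tau$ is imposed in this section, and $\delta$ denotes any number with $h+\tau\le\delta\le1$.

Let $D_i$ be the barycentric dual cell of $x_i$, with area $m_i=\int\varphi_i\,dx$. For $w\in V_h$ write $w_i=w(x_i)$, and let $Jw$ be the function equal to $w_i$ on $D_i$. The lumped inner product is $(w,z)_h=(Jw,Jz)$, with norm $\|\cdot\|_h$. The adjoint $\Pi:L^2\to V_h$ of $J$ takes averages over the cells $D_i$. Define $A_h$ by $(A_hw,z)_h=a_h(w,z)$, where
\begin{equation}\label{edge}
a_h(w,z)=(\nabla w,\nabla z)+(w,z)_h=\sum_{i<j}a_{ij}(w_i-w_j)(z_i-z_j)+\sum_im_iw_iz_i .
\end{equation}
We use the usual interpolation and inverse inequalities \cite{BrS}, and the standard bounds
\begin{gather}
\|w\|_{L^2}\le\|w\|_h\le2\|w\|_{L^2},\qquad\|Jw-w\|_{L^2}\le Ch\|\nabla w\|_{L^2}\qquad(w\in V_h),\label{fe1}\\
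a_h(\Pi y,\Pi y)^{1/2}+h^{-1}\|J\Pi y-y\|_{L^2}\le C\|y\|_{H^1}\qquad(y\in H^1).\label{fe2}
\end{gather}

Let $d_i=\varphi_i/m_i$. The renormalization constants depend on the node:
\[
c_i=\bigl((A_h+\tfrac\tau2A_h^2)^{-1}d_i,d_i\bigr)_h .
\]
The method determines $u^n\in V_h$ from
\begin{equation}\label{scheme}
(u^n-u^{n-1},z)_h+\tau a_h(u^n,z)+\tau(I_hf^n,z)_h=\sqrt2\,(W(t_n)-W(t_{n-1}),Jz)
\end{equation}
for all $z\in V_h$, where
\[
f^n(x_i)=\int\al\exp\bigl(\al u_i^n-\tfrac{\al^2}2c_i\bigr)\,\nu(d\al).
\]
Each step minimizes a strictly convex coercive function, so it has a unique solution.

Put $B=(I+\tau A_h)^{-1}$ and $K_h(r)=JB^{\lceil r/\tau\rceil}\Pi$. The stationary solution $Z^n$ of \eqref{scheme} with $\nu=0$ is given by
\[
JZ^n=\sqrt2\int_{-\infty}^{t_n}K_h(t_n-s)\,dW(s).
\]
Since
\begin{equation}\label{geom}
2\tau\sum_{l\ge1}B^{2l}=(A_h+\tfrac\tau2A_h^2)^{-1},
\end{equation}
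the variance of $Z_i^n$ is $c_i$. We start the method from $u^0=Z^0+\Pi v_0$ and set $v^n=u^n-Z^n$.

A bar denotes the piecewise constant reconstruction: $\bar v(t)=Jv^n$ for $t\in(t_{n-1},t_n]$, and likewise for other sequences. Let $\bar M_\al(t)=\exp(\al Z_i^n-\al^2c_i/2)$ on $(t_{n-1},t_n]\times D_i$. Then $\E\bar M_\al=1$, and
\begin{equation}\label{veq}
(v^n-v^{n-1},z)_h+\tau a_h(v^n,z)+\int_{t_{n-1}}^{t_n}\!\int(g_\al(\bar v)\bar M_\al,Jz)\,\nu(d\al)\,dt=0 .
\end{equation}
The symbol $\int_Q$ denotes integration over $(0,T)\times\D\times[-\al_0,\al_0]$ against $dt\,dx\,\nu(d\al)$.

\subsection{Stability estimates for $v^n$}

Define
\[
\gamma(s)=\frac{\sinh(\al_*s)}{\al_*},\qquad\Gamma(s)=\int_0^s\gamma(y)\,dy,\qquad g_\al^R(s)=g_\al([s]_R),
\]
with $\gamma(s)=s$ if $\al_*=0$. The choice of $\gamma$ ensures that, for $\nu$-almost every $\al$,
\begin{equation}\label{wrong}
|g_\al(s)\gamma(s)|\le C_0\qquad\text{whenever }\al s\le0 .
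\end{equation}
One can take $C_0=\al_0/(2\al_*)$ if $\al_*>0$, and $C_0=1$ otherwise. Considering the two signs of $\al s$ separately, we deduce
\begin{equation}\label{tail}
g_\al\gamma\ge|g_\al\gamma|-2C_0,\qquad|g_\al-g_\al^R|\le\frac{|g_\al\gamma|+C_0}{\gamma(R)}\quad(R>0).
\end{equation}

\begin{theorem}\label{stab}
Under \eqref{mesh}, and for any finite $\al_0$,
\begin{equation}\label{energy}
\E\Bigl[\sup_{t\le T}\int_\D\Gamma(\bar v)\,dx+\tau\sum_{n=1}^Na_h(v^n,v^n)+\int_Q|g_\al(\bar v)\gamma(\bar v)|\bar M_\al\Bigr]\le C .
\end{equation}
In particular,
\begin{equation}\label{tailE}
\E\int_Q|g_\al(\bar v)-g_\al^R(\bar v)|\bar M_\al\le\frac C{\gamma(R)} .
\end{equation}
\end{theorem}

\begin{proof}
Take $z=I_h\gamma(v^n)$ in \eqref{veq}. Convexity of $\Gamma$ gives
\[
(v^n-v^{n-1},z)_h\ge\sum_im_i\bigl(\Gamma(v_i^n)-\Gamma(v_i^{n-1})\bigr).
\]
Since $\gamma'\ge1$ and $\gamma(0)=0$, formulas \eqref{mesh} and \eqref{edge} give $a_h(v^n,z)\ge a_h(v^n,v^n)$. Sum over $n$ and use the first inequality in \eqref{tail}. The quantity in brackets in \eqref{energy} is then at most $C(1+\int_Q\bar M_\al)$ on every path. This has bounded expectation because $\E\bar M_\al=1$. The second inequality in \eqref{tail} now gives \eqref{tailE}.
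\end{proof}

\subsection{Estimates for the discrete Gaussian field and its exponentials}

To cover all of \eqref{sub}, we need the variance of the discrete field with the correct leading constant. It follows from positivity and the inclusion $V_h\subset H^1$.

\begin{lemma}\label{adm}
The family $K_h$ is admissible, uniformly in $h$ and $\tau$. Moreover, $c_i\le\frac\beta{4\pi}\log h^{-2}+C$.
\end{lemma}

\begin{proof}
{\bf Step 1.} By \eqref{mesh}, the function $y(s)=e^{-sA_h}d_i$ is nonnegative, and its integral is $e^{-s}$. Nash's inequality $\|y\|_{L^2}^2\le C\|y\|_{L^1}\|y\|_{H^1}$ and \eqref{fe1} give $\frac d{ds}\|y\|_h^2\le-c\|y\|_h^4$ with $c>0$. Hence $\|y(s)\|_h^2\le C\min(s^{-1},h^{-2})$. Using
\[
B^k=\frac1{(k-1)!}\int_0^\infty s^{k-1}e^{-s}e^{-\tau sA_h}\,ds,
\]
we obtain for $k\ge1$
\begin{equation}\label{nash}
B^kd_i\ge0,\qquad(B^kd_i,1)_h\le1,\qquad\|B^kd_i\|_h^2\le C\min\bigl((k\tau)^{-1},h^{-2}\bigr).
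\end{equation}
For $x\in D_i$ we have $K_h(r;x,\cdot)=JB^{\lceil r/\tau\rceil}d_i$. This proves \eqref{K1}.

{\bf Step 2.} Let $0<r\le1$, $k=\lceil r/\tau\rceil$ and $y=B^kd_i$. By \eqref{geom} and \eqref{nash}, the left side of \eqref{K2} is at most
\[
2\tau\sum_{l\ge k}\|B^ld_i\|_h^2\le2\tau\|y\|_h^2+(A_h^{-1}y,y)_h\le C+(A_h^{-1}y,y)_h .
\]
Writing $(y,z)_h=(Jy,z)+(Jy,Jz-z)$ and using \eqref{fe1}, we find
\[
(A_h^{-1}y,y)_h^{1/2}=\sup_{z\ne0}\frac{(y,z)_h}{a_h(z,z)^{1/2}}\le(A^{-1}Jy,Jy)^{1/2}+Ch\|y\|_h .
\]
The last term is bounded by \eqref{nash}.

For $0<\ell\le1$, the kernel of $A^{-1}$ is at most
\[
\frac1{2\pi}\log\frac1\ell+\frac1{2\pi}\log^+\frac\ell{|x-x'|}+C .
\]
By Young's convolution inequality, the middle term contributes at most $C\ell^2\|y\|_h^2$ to $(A^{-1}Jy,Jy)$. Choose $\ell^2=\max(r,h^2)$. Then \eqref{nash} gives $(A^{-1}Jy,Jy)\le\frac1{4\pi}\log\ell^{-2}+C$. Since $\beta>1$, the left side of \eqref{K2} is at most $\frac\beta{4\pi}\log\ell^{-2}+C$. This proves \eqref{K2}, and letting $r\to0$ bounds $c_i$.
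\end{proof}

\begin{lemma}\label{lin}
{\rm(a)} If $k\ge2$ and $0<r\le k\tau\le r+2\tau$, then
\[
\|S(r)-JB^k\Pi\|_{\HS}^2\le C(hr^{-2}+\tau r^{-3}).
\]
{\rm(b)} Let $F\in L^2((0,T)\times\D)$. Let $w$ solve $\partial_tw+Aw=-F$ with $w(0)=v_0$, and define
\begin{equation}\label{wn}
w^n=B\Bigl(w^{n-1}-\Pi\int_{t_{n-1}}^{t_n}F\,dt\Bigr),\qquad w^0=\Pi v_0 .
\end{equation}
Then $\sup_{t\le T}\|w(t)-\bar w(t)\|_{L^2}\le C\delta^{1/8}\bigl(1+\|F\|_{L^2((0,T)\times\D)}\bigr)$.
\end{lemma}

\begin{proof}
(a) The interpolation estimates and \eqref{fe1} give
\begin{equation}\label{cons}
|a_h(I_h\zeta,z)-(A\zeta,Jz)|\le Ch\|\zeta\|_{H^2}\|z\|_{H^1}\qquad(\zeta\in H^2,\ z\in V_h).
\end{equation}
Hence the self-adjoint operators $G=A^{-1}$ and $G_h=JA_h^{-1}\Pi$ satisfy $\|G-G_h\|_{L^2\to L^2}\le Ch$. By \eqref{fe1} and the min-max principle, the $j$-th eigenvalues of both $A$ and $A_h$ are at least $cj$. So the $j$-th singular value of $G-G_h$ is at most $C\min(h,1/j)$, and $\|G-G_h\|_{\HS}^2\le Ch$.

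For a Lipschitz function $\phi$ one has $\|\phi(G)-\phi(G_h)\|_{\HS}\le\operatorname{Lip}(\phi)\|G-G_h\|_{\HS}$. This is seen by taking matrix elements between an eigenbasis of $G$ and an eigenbasis of $G_h$. The function $\phi(s)=e^{-r/s}$, $\phi(0)=0$, has Lipschitz constant at most $1/r$ on $[0,\infty)$. Therefore
\[
\|S(r)-Je^{-rA_h}\Pi\|_{\HS}^2\le Chr^{-2}.
\]

For $\lambda>0$ we have $(1+\tau\lambda)^k\ge(k\tau\lambda)^2/4$, as well as
\[
0\le(1+\tau\lambda)^{-k}-e^{-k\tau\lambda}\le k\tau^2\lambda^2(1+\tau\lambda)^{-k},\qquad|e^{-k\tau\lambda}-e^{-r\lambda}|\le2\tau\lambda e^{-r\lambda}.
\]
Thus $|(1+\tau\lambda)^{-k}-e^{-r\lambda}|\le C\min(\tau/r,(r\lambda)^{-2})$, and the square of this difference is at most $C\tau r^{-3}\lambda^{-2}$. Summing over the eigenvalues of $A_h$ completes (a).

(b) For $0<r\le T$ and $r\le k\tau\le r+2\tau$, part (a) gives
\[
\|S(r)-JB^k\Pi\|_{L^2\to L^2}^2\le C\min(1,\delta r^{-3}).
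\]
The case $k=1$ is trivial here. The integral of the right side over $(0,T)$ is at most $C\delta^{1/3}$. By Duhamel's formula, the part of $w-\bar w$ due to $F$ is therefore at most $C(\delta^{1/6}+\tau^{1/2})\|F\|_{L^2}$.

The part due to $v_0$ is at most $C\delta^{1/2}t^{-3/2}$. Comparing both solutions with $v_0$ and using \eqref{fe2}, it is also at most $C((t+\tau)^{1/2}+h)$. Use the first bound for $t\ge\delta^{1/4}$ and the second otherwise.
\end{proof}

Let $\bar Y^\eps(t)$ and $\bar M_\al^\eps(t)$ be the conditional expectations of $\bar Z(t)$ and $\bar M_\al(t)$ given $\F_{t-\eps}$. For $t\in(t_{n-1},t_n]$ they are the objects of Lemma \ref{chaos} for the family $K_h$, the time $t_n$ and $r=\eps+t_n-t$.

\begin{lemma}\label{dchaos}
Let $\max(2\tau,h^2)\le\eps\le\frac12$. Uniformly in $t$ and $|\al|\le\al_0$,
\begin{equation}\label{coarse}
\bigl(\E\|\bar Y^\eps(t)-Y^\eps(t)\|_{L^2}^2\bigr)^{1/2}+\E\|\bar M_\al^\eps(t)-M_\al^\eps(t)\|_{L^1}\le C\delta^{1/2}\eps^{-1}.
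\end{equation}
Moreover, there are random variables $\mathcal N_\al(t)$ with $\|\mathcal N_\al(t)\|_{L^p(\Omega)}\le C\eps^{\kappa/2}$ such that
\begin{equation}\label{fine}
|(\bar M_\al(t)-\bar M_\al^\eps(t),J\psi)|\le\mathcal N_\al(t)\,\|\psi\|_{L^\infty}^{1-2\theta}a_h(\psi,\psi)^\theta\qquad\forall\,\psi\in V_h .
\end{equation}
\end{lemma}

\begin{proof}
By the It\^o isometry and Lemma \ref{lin}(a),
\[
\E\|\bar Y^\eps-Y^\eps\|_{L^2}^2\le C\int_\eps^\infty(hr^{-2}+\tau r^{-3})\,dr\le C\delta\eps^{-2}.
\]
Together with \eqref{wick}, this gives \eqref{coarse}.

Let $\mu=\bar M_\al-\bar M_\al^\eps$ and write $(\mu,J\psi)=(\mu,\psi)+(\mu,J\psi-\psi)$. By \eqref{pairing}, \eqref{interp} and \eqref{fe1}, inequality \eqref{fine} holds with
\[
\mathcal N_\al=C\bigl(\|\mu\|_X+h^{2\theta}\|\mu\|_{L^p}\bigr).
\]
Lemma \ref{adm} and \eqref{Xrate} control the first term. By the bound on $c_i$ and Jensen's inequality, the second has $L^p(\Omega)$ norm at most $Ch^{2\theta-2b}\le C\eps^\kappa$.
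\end{proof}

\subsection{Error estimates}

Existence for \eqref{shift} is not yet available, so we first compare $\bar v$ with the solution of a regularized equation. For $\delta\le2^{-20}$ set
\begin{equation}\label{par}
\eps=\delta^{1/20},\qquad R=\frac{\kappa|\log\delta|}{160\,\al_0},\qquad\Lambda=e^{\al_0R}=\delta^{-\kappa/160}.
\end{equation}
Then Lemma \ref{dchaos} applies. The functions $g_\al^R$ are nondecreasing, and their sup norms and Lipschitz constants are at most $C\Lambda$. Let $w=w_\delta$ solve
\begin{equation}\label{reg}
\partial_tw+Aw=-F,\qquad F=\int g_\al^R(w)M_\al^\eps\,\nu(d\al),\qquad w(0)=v_0 .
\end{equation}
Almost surely, $M_\al^\eps$ is continuous in $(\al,t,x)$. Picard iteration therefore gives a unique adapted solution in $C([0,T];L^2)$. It depends on $\delta$, but not otherwise on the discretization. Define
\[
\mathcal R(\delta)=\begin{cases}\delta^\sigma,\quad\sigma=\kappa\al_*/(320\,\al_0),&\text{if }\al_*>0,\\ |\log\delta|^{-1/2},&\text{if }\al_*=0.\end{cases}
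\]

\begin{theorem}\label{comp}
Assume \eqref{sub} and \eqref{mesh}. If $h+\tau\le\delta\le2^{-20}$, then
\[
\E\sup_{t\le T}\|\bar v(t)-w_\delta(t)\|_{L^1}\le C\mathcal R(\delta).
\]
\end{theorem}

\begin{proof}
Define $w^n$ by \eqref{wn}, with $F$ from \eqref{reg}. Lemma \ref{lin}(b) and \eqref{mom} give
\begin{equation}\label{werr}
\Bigl(\E\sup_{t\le T}\|w-\bar w\|_{L^2}^2\Bigr)^{1/2}\le C\Lambda\delta^{1/8}\eps^{-1}.
\end{equation}

Let $e^n=v^n-w^n$, so that $e^0=0$. Subtract the equation for $w^n$ from \eqref{veq}, and test with $z^n=I_h[e^n]_1$. By convexity of $\Theta$, \eqref{mesh} and \eqref{edge},
\[
(e^n-e^{n-1},z^n)_h+\tau a_h(e^n,z^n)\ge\sum_im_i\bigl(\Theta(e_i^n)-\Theta(e_i^{n-1})\bigr)+\tau a_h(z^n,z^n).
\]
The difference of the drifts is
\begin{align*}
g_\al(\bar v)\bar M_\al-g_\al^R(w)M_\al^\eps
={}&\bigl(g_\al(\bar v)-g_\al^R(\bar v)\bigr)\bar M_\al+g_\al^R(\bar v)(\bar M_\al-\bar M_\al^\eps)\\
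&+g_\al^R(\bar v)(\bar M_\al^\eps-M_\al^\eps)+\bigl(g_\al^R(\bar w)-g_\al^R(w)\bigr)M_\al^\eps\\
&+\bigl(g_\al^R(\bar v)-g_\al^R(\bar w)\bigr)M_\al^\eps\\
=:{}&T_1+T_2+T_3+T_4+T_5 .
\end{align*}
It is multiplied by $\bar z=[\bar v-\bar w]_1$, which satisfies $|\bar z|\le1$. By monotonicity, $T_5\bar z\ge0$. From \eqref{tailE}, \eqref{coarse}, \eqref{werr} and \eqref{mom},
\[
\E\int_Q|T_1|\le\frac C{\gamma(R)},\qquad\E\int_Q|T_3|\le\frac{C\Lambda\delta^{1/2}}\eps,\qquad\E\int_Q|T_4|\le\frac{C\Lambda^2\delta^{1/8}}{\eps^2}.
\]

To estimate $T_2$, apply \eqref{fine} to $\psi=I_h(g_\al^R(v^n)z^n)$. Its nodal values satisfy
\[
|\psi_i|\le C\Lambda|z_i^n|,\qquad|\psi_i-\psi_j|\le C\Lambda\bigl(|v_i^n-v_j^n|+|z_i^n-z_j^n|\bigr).
\]
Using \eqref{mesh} once more, we get $a_h(\psi,\psi)\le C\Lambda^2y_n$, where $y_n=a_h(v^n,v^n)+a_h(z^n,z^n)$. Young's inequality with $\eta=\eps^{\kappa/2}\le1$ gives
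\[
\int|(T_2,\bar z)|\,\nu(d\al)\le C\Lambda y_n^\theta\int\mathcal N_\al\,\nu(d\al)\le\eta y_n+C\Lambda^p\eta^{1-p}\int\mathcal N_\al^p\,\nu(d\al).
\]
The term $\eta a_h(z^n,z^n)$ is absorbed by the left side. By Theorem \ref{stab} and Lemma \ref{dchaos}, the time integral of the remaining terms has expectation at most $C\Lambda^p\eta$.

Summing over $n$ and inserting \eqref{par}, we arrive at
\[
\E\sup_{t\le T}\int_\D\Theta(\bar e)\,dx\le\frac C{\gamma(R)}+C\Lambda^2\bigl(\eps^{\kappa/2}+\delta^{1/8}\eps^{-2}\bigr)\le\frac C{\gamma(R)}+C\delta^{\kappa/80}\le C\mathcal R(\delta)^2 .
\]
The claim follows from $|s|\le(2\Theta(s))^{1/2}+2\Theta(s)$ and \eqref{werr}.
\end{proof}

\begin{theorem}\label{main}
Assume \eqref{sub}. For every $T>0$, problem \eqref{shift} has a solution $v$, which is adapted and pathwise unique. Let $u=Z+v$. If \eqref{mesh} holds and $\delta=h+\tau\le2^{-20}$, then the solution of \eqref{scheme} satisfies
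\begin{equation}\label{err}
\E\sup_{t\le T}\|v(t)-\bar v(t)\|_{L^1}+\sup_{t\le T}\E\|u(t)-\bar u(t)\|_{H^{-2}}\le C\mathcal R(\delta).
\end{equation}
\end{theorem}

\begin{proof}
Uniqueness is Lemma \ref{uniq}. We construct $v$ and prove \eqref{err} in Step 1, and verify the equation in Steps 2 and 3.

{\bf Step 1.} By Theorem \ref{comp}, all numerical solutions with $h+\tau\le\delta$ lie within $C\mathcal R(\delta)$ of the same process $w_\delta$ in the norm $\E\sup_t\|\cdot\|_{L^1}$. Hence they converge to a limit $v$ as $h+\tau\to0$, and
\[
\E\sup_{t\le T}\|v-w_\delta\|_{L^1}\le C\mathcal R(\delta).
\]
It follows that $v$ is adapted, that its paths are continuous in $L^1$, and that the first term of \eqref{err} obeys the stated bound. By \eqref{energy}, \eqref{fe1} and weak compactness,
\begin{equation}\label{vH1}
\E\int_0^T\|v\|_{H^1}^2\,dt\le C .
\end{equation}

Since $A^{-1}$ is Hilbert--Schmidt, the It\^o isometry gives
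\[
\E\|Z-Y^\eps\|_{H^{-2}}^2+\E\|\bar Z-\bar Y^\eps\|_{H^{-2}}^2\le C\eps .
\]
With \eqref{coarse} and \eqref{par}, this yields $\E\|Z(t)-\bar Z(t)\|_{H^{-2}}\le C\delta^{1/40}$. The embedding $L^1\subset H^{-2}$ completes the proof of \eqref{err}.

{\bf Step 2.} Let $\chi_\al(s)$ be measurable in $\al$, and bounded and Lipschitz in $s$ uniformly in $\al$. Let $\zeta\in C^\infty(\D)$ and $t\le T$. We claim that, as $h+\tau\to0$,
\begin{equation}\label{lim}
\int_0^t\!\!\int(\chi_\al(\bar v)\bar M_\al,JI_h\zeta)\,\nu(d\al)\,ds\longrightarrow\int_0^t\!\!\int\langle M_\al,\chi_\al(v)\zeta\rangle\,\nu(d\al)\,ds
\end{equation}
in $L^1(\Omega)$. In this step constants may depend on $\chi$ and $\zeta$, and $\eps\in(0,\frac12]$ is a free parameter.

By \eqref{edge}, the function $\psi=I_h(\chi_\al(v^n)\zeta)$ satisfies $a_h(\psi,\psi)\le C(1+a_h(v^n,v^n))$. By \eqref{fine}, \eqref{energy} and H\"older's inequality, replacing $\bar M_\al$ by $\bar M_\al^\eps$ changes the left side of \eqref{lim} by at most $C\eps^{\kappa/2}$ in $L^1(\Omega)$. By \eqref{pairing}, \eqref{Xrate} and \eqref{vH1}, the same holds when $M_\al$ is replaced by $M_\al^\eps$ on the right. For fixed $\eps$, the modified left side converges to the modified right side, by \eqref{coarse}, Step 1 and dominated convergence. Letting $\eps\to0$ proves \eqref{lim}.

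{\bf Step 3.} Apply \eqref{lim} with $\zeta=1$ and $\chi_\al(s)=|g_\al(s)\gamma(s)|\min(1,(k-|s|)^+)$. Letting $k\to\infty$, we obtain from \eqref{energy} and monotone convergence
\[
\E\int_0^T\!\!\int\langle M_\al,|g_\al(v)\gamma(v)|\rangle\,\nu(d\al)\,dt\le C .
\]
By \eqref{tail}, the drift is therefore integrable, and \eqref{tailE} also holds for $v$ and $M_\al$, for every $R>0$.

Now take $z=I_h\zeta$ in \eqref{veq} and sum up to the index $n$ with $t\in(t_{n-1},t_n]$. By Step 1, \eqref{energy} and \eqref{fe1}, the linear terms converge in $L^1(\Omega)$ to those of \eqref{sol}. In both the discrete and the limiting drift, replacing $g_\al$ by $g_\al^R$ costs at most $C/\gamma(R)$ in $L^1(\Omega)$. For fixed $R$, the interval $(t,t_n)$ contributes $O(\tau)$, and \eqref{lim} applies with $\chi_\al=g_\al^R$. Letting $R\to\infty$ shows that \eqref{sol} holds almost surely for each $t$ and $\zeta$. By continuity in $t$ and separability of $C^2(\D)$, it holds almost surely for all $t$ and $\zeta$ at once.
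\end{proof}

\begin{corollary}
If $\al_*>0$, then for every $q\in[1,\infty)$,
\[
\E\sup_{t\le T}\|v(t)-\bar v(t)\|_{L^q}^q\le C_q\,\delta^{\sigma/2}.
\]
\end{corollary}

\begin{proof}
Since $\Gamma$ grows exponentially, \eqref{energy} bounds $\E\sup_t\int_\D|\bar v|^{2q-1}dx$. Fatou's lemma gives the same bound for $v$. Apply the Cauchy--Schwarz inequality to $|e|^q=|e|^{1/2}|e|^{q-1/2}$ with $e=v-\bar v$, and use \eqref{err}.
\end{proof}

\begin{corollary}\label{inv}
The measure $\rho_\nu$ is invariant for \eqref{spde}. More precisely, let $v_0=0$ and $V=\int\langle M_\al(0),1\rangle\,\nu(d\al)$. Under the probability measure proportional to $e^{-V}d\P$, the law of $u(t)$ is $\rho_\nu$ for every $t\ge0$.
\end{corollary}

\begin{proof}
The change of measure gives $u(0)$ the law $\rho_\nu$ and does not affect the noise after time zero. Consider the semidiscrete version of \eqref{scheme}, in which $K_h(r)=Je^{-rA_h}\Pi$ and $c_i=(A_h^{-1}d_i,d_i)_h$. The proofs above apply to it with $\tau=0$: sums become integrals, the chain rule replaces convexity, and the time error in Lemma \ref{lin} is absent. Its solution $u_h$ therefore satisfies $Ju_h(t)\to u(t)$ in $L^1(\Omega;H^{-2})$.

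The process $\Pi W$ is a standard Brownian motion in $(V_h,(\cdot,\cdot)_h)$. So $u_h$ is the finite-dimensional Langevin diffusion for the uniformly convex potential $\frac12a_h(\phi,\phi)+U_h(\phi)$, where
\[
U_h(\phi)=\sum_im_i\int\exp\bigl(\al\phi_i-\tfrac{\al^2}2c_i\bigr)\,\nu(d\al)\ge0 .
\]
Its invariant law is the law of $u_h(0)$ reweighted by $e^{-U_h}$. Hence, for bounded Lipschitz $\Psi$ on $H^{-2}$,
\[
\E\bigl[\Psi(Ju_h(t))e^{-U_h(u_h(0))}\bigr]=\E\bigl[\Psi(Ju_h(0))e^{-U_h(u_h(0))}\bigr].
\]
By \eqref{weak} with $\psi=1$ and \eqref{coarse}, $U_h(u_h(0))\to V$ in $L^1(\Omega)$. Let $h\to0$.
\end{proof}

\begin{remark}
(a) The number $8\pi$ enters only through the condition $\kappa>0$. Bounded $H^1$ functions can be paired with measures of $L^p$-regularity $-2\theta$, while the chaos has $L^p$-regularity $-2b$. The proof never uses a pointwise bound on $e^{\al v}$, which is why the sign restriction of \cite{HKK2} is not needed.

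(b) The exponent $\sigma$ is small, and we do not claim that it is optimal. If the charges accumulate at zero, the well-posedness statement is unchanged, but the rate we prove is only logarithmic.
\end{remark}

\section{Sharpness of the subcritical range}\label{sec4}

The method \eqref{scheme}, Theorem \ref{stab} and Lemma \ref{lin} do not require \eqref{sub}. Above the threshold, $\bar M_\al$ still has mean one, but it concentrates on sets of vanishing capacity and no longer acts on the solution. A similar effect is known for semilinear elliptic equations with measure data \cite{BMP}.

\begin{theorem}\label{triv}
Let $\nu$ be supported in $\{\al_*\le|\al|\le\al_0\}$, where $8\pi<\al_*^2\le\al_0^2<\infty$. Assume \eqref{mesh} and $h^2/2\le\tau\le h^2$. Then there is $\sigma'>0$ such that, for small $h$,
\[
\E\sup_{t\le T}\|\bar v(t)-S(t)v_0\|_{L^1}\le Ch^{\sigma'}.
\]
\end{theorem}

\begin{proof}
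{\bf Step 1.} We bound $c_i$ from below. Let $L=\frac1{2\pi}\log\frac1h$, $\zeta=A^{-1}S(h^2;x_i,\cdot)$ and $z=I_h\zeta$. By \eqref{diag},
\[
\zeta(x_i)=L+O(1),\qquad\|\zeta\|_{H^1}^2=L+O(1),\qquad\|\zeta\|_{H^2}\le C/h .
\]
The interpolation estimates give $a_h(z,z)^{1/2}\le\sqrt L+C$. By \eqref{cons} and the inverse inequality, $\|A_hz\|_h\le C/h$. The Cauchy--Schwarz inequality then yields, uniformly in $i$,
\[
c_i\ge\frac{z_i^2}{a_h(z,z)+\frac\tau2\|A_hz\|_h^2}\ge(1-o(1))L .
\]

{\bf Step 2.} Fix $\vartheta\in(0,1)$ with $\vartheta^2\al_*^2>8\pi$. Define $\chi^n\in V_h$ by $\chi_i^n=1$ if $|Z_i^n|\le\vartheta\al_*c_i$, and $\chi_i^n=0$ otherwise. Weighting $\P$ by $\exp(\al Z_i^n-\al^2c_i/2)$ shifts $Z_i^n$ by $\al c_i$. Gaussian tail bounds and Step 1 therefore give $\sigma_1>0$ such that
\begin{equation}\label{cut}
\begin{aligned}
\P(\chi_i^n=0)&\le2e^{-\vartheta^2\al_*^2c_i/2}\le Ch^{2+\sigma_1},\\
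\E[\bar M_\al\bar\chi]&\le\max_ie^{-(1-\vartheta)^2\al_*^2c_i/2}\le Ch^{\sigma_1}.
\end{aligned}
\end{equation}
The inverse inequality, applied to $1-\chi^n$, gives $\E\|\nabla\chi^n\|_{L^2}^2\le Ch^{\sigma_1}$.

{\bf Step 3.} Let $w^n=B^n\Pi v_0$ and $e^n=v^n-w^n$. We have $\|w^n\|_{L^\infty}\le\|v_0\|_{L^\infty}$ and $\tau\sum_na_h(w^n,w^n)\le C$. Test the equation for $e^n$ with $z^n=I_h(\chi^n[e^n]_1)$. Since $\Theta$ is convex and $0\le\Theta(s)\le|s|$,
\[
\sum_im_i\bigl(\Theta(e_i^n)-\Theta(e_i^{n-1})\bigr)\le(e^n-e^{n-1},z^n)_h+\sum_im_i(1-\chi_i^n)|e_i^n| .
\]
On each edge, $(e_i^n-e_j^n)(z_i^n-z_j^n)\ge-|e_i^n-e_j^n|\,|\chi_i^n-\chi_j^n|$. So \eqref{mesh} implies
\[
a_h(e^n,z^n)\ge-\|\nabla e^n\|_{L^2}\|\nabla\chi^n\|_{L^2}.
\]
Summing over $n$, we obtain
\[
\sup_{t\le T}\int_\D\Theta(\bar e)\,dx\le\sum_{n,i}m_i(1-\chi_i^n)|e_i^n|+\tau\sum_n\|\nabla e^n\|_{L^2}\|\nabla\chi^n\|_{L^2}+\int_Q|g_\al(\bar v)|\bar M_\al\bar\chi .
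\]

We take expectations term by term. By \eqref{energy}, $\E\sum_im_i|e_i^n|^q\le C_q$ for every $q$. H\"older's inequality and \eqref{cut} bound the first term by $C_qh^{-2+(2+\sigma_1)(1-1/q)}$, which is at most $Ch^{\sigma_1/2}$ for large $q$. The second term is at most $Ch^{\sigma_1/2}$ by \eqref{energy} and Step 2. By \eqref{tailE} and \eqref{cut}, the third is at most $C/\gamma(R)+Ce^{\al_0R}h^{\sigma_1}$ for every $R>0$. With $e^{\al_0R}=h^{-\sigma_1/2}$, all three terms are bounded by a positive power of $h$. We conclude with $|s|\le(2\Theta(s))^{1/2}+2\Theta(s)$ and Lemma \ref{lin}(b) for $F=0$.
\end{proof}

\begin{remark}
For the sinh-Gordon model, Theorems \ref{main} and \ref{triv} identify the limit of the method for every charge except $\al^2=8\pi$. That endpoint is not treated here.
\end{remark}

\end{document}
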